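\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\x}{\times}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\lst}{\lambda_{\mathrm{st}}}
\numberwithin{equation}{section}

\begin{document}
\title[Product handles and Liouville structures]{Product Handles and the Existence of Liouville Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $W$ be a compact almost complex manifold with boundary, of dimension $2n\geq 6$. By a theorem of Eliashberg, $W$ is a Liouville domain if it is built from handles of index at most $n$. We prove that handles of index at most $2n-4$ can be allowed. The same holds for cobordisms with an arbitrary contact structure on the negative end. In particular, $V\x D^4$ is a Liouville domain for every compact almost complex manifold $V$. The three highest indices are not covered.
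\end{abstract}

\maketitle

\section{Introduction}

A fundamental problem of symplectic topology, going back to Eliashberg and Gromov \cite{eg}, is to decide which compact manifolds with boundary are Liouville domains. An almost complex structure is necessary, and from dimension six on no further obstruction is known. The usual way to prove existence is to attach one handle after another, and it works up to the middle dimension.

Let $W$ be a cobordism of dimension $2n$, i.e.\ a compact smooth manifold with $\partial W=\partial_-W\sqcup\partial_+W$. We say that $W$ has \emph{index at most $k$} if it arises from $\partial_-W\x[0,1]$ by attaching handles of index at most $k$. A $1$-form $\lambda$ on $W$ is a \emph{Liouville form} if $d\lambda$ is symplectic and the vector field $X$ with $\iota_Xd\lambda=\lambda$ points inwards along $\partial_-W$ and outwards along $\partial_+W$. For $\partial_-W=\emptyset$ one speaks of a \emph{Liouville domain}.

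We encode almost complex structures by non-degenerate $2$-forms, which need not be closed. Homotopies of such forms are always meant to be through non-degenerate forms. A \emph{formal Liouville cobordism} is a cobordism $W$ with a non-degenerate $2$-form $\eta$ which equals $d(e^t\alpha)$ on a collar $\partial_-W\x[0,\epsilon)$, for a given contact form $\alpha$. We call it \emph{realizable} if there is a Liouville form $\lambda$ such that $\lambda=e^t\alpha$ near $\partial_-W$ and $d\lambda$ is homotopic to $\eta$ relative to a neighborhood of $\partial_-W$. The classical existence result is

\begin{thm}[\cite{el}, {\cite[Thm.~13.1]{ce}}]\label{elia}
A formal Liouville cobordism of dimension $2n\geq6$ and of index at most $n$ is realizable.
\end{thm}

The structures obtained in this way are Weinstein, and a Weinstein cobordism always has index at most $n$. Liouville domains need not obey this bound. Examples with disconnected boundary were found by McDuff \cite{mc}, Geiges \cite{ge} and Mitsumatsu \cite{mi} in low dimensions, and by Massot, Niederkr\"uger and Wendl \cite{mnw} in all dimensions. Further non-Weinstein domains appear in \cite{bcs}, \cite{hu}, \cite{bgmz} and \cite{acs}. These constructions yield particular manifolds and do not allow one to prescribe $W$. The closest general result is due to Eliashberg and Murphy \cite{emu}. They remove the bound on the index for connected cobordisms with non-empty ends, provided that the negative end is overtwisted. Overtwisted manifolds have no Liouville fillings, so this does not apply to domains. Our result needs no assumption on the negative end.

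\begin{thm}\label{main}
A formal Liouville cobordism of dimension $2n\geq 6$ and of index at most $2n-4$ is realizable.
\end{thm}

For $n\geq4$ the condition on the index says that the pair $(W,\partial_+W)$ is $3$-connected \cite{wall}. The theorem goes beyond Thm.~\ref{elia} as soon as $2n\geq10$. It has the following immediate consequences.

\begin{cor}\label{cor}
Let $W$ be one of the following manifolds, of dimension at least six:
\begin{enumerate}
\item the total space of a linear disc bundle of rank at least $4$ over a compact manifold,
\item the complement of an open ball in a closed $3$-connected manifold.
\end{enumerate}
Then every homotopy class of almost complex structures on $W$ is induced by the structure of a Liouville domain.
\end{cor}

Thus the existence problem is solved after multiplication with $D^4$, in all dimensions. For instance, $S^{k}\x D^{2n-k}$ is a Liouville domain for all $k\leq 2n-4$, although for $k>n$ it does not even have the homotopy type of a Weinstein domain of that dimension. We stress that Thm.~\ref{main} falls short of a complete answer. Handles of index $2n-3$, $2n-2$ and $2n-1$ are not treated, and the contact structure on $\partial_+W$ is not prescribed.

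Our strategy has a parallel in F\"uhring's smooth version of Baas-Sullivan theory \cite{f}. He fixes a family $\sP$ of closed manifolds which carry the desired geometry, in his case positive scalar curvature. A topological argument represents the bordism classes in question by smooth manifolds covered by products $P\x B$ with $P\in\sP$. The geometry is then extended over one product after another, after a suitable shrinking. We do the same for handle decompositions. Our family $\sP$ consists of solvmanifolds from \cite{mnw} and their products with a circle. We show that a handle of index $k>n$ can be traded for handles of smaller index and one piece $P\x D^1\x D^{2n-k}$ with $P\in\sP$. This piece inherits a Liouville form from $P$. It can be shrunk until Gromov's $h$-principle for contact embeddings applies to its attaching map. This takes the place of the compatibility conditions on overlaps in \cite{f}.

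The main difficulty is that the pieces have to fit into an arbitrary $W$, for example into a domain in $\R^{2n}$. For this we prove that suitable finite coverings of the solvmanifolds embed into Euclidean space in codimension three, whatever their dimension.\bigskip

\noindent\textbf{Overview.} Section~\ref{top} is topological. We introduce $\sP$-handlebodies, show that every cobordism as in Thm.~\ref{main} is one, and construct the family $\sP$. In section~\ref{geo} we prove that $\sP$-handlebodies are realizable.

\section{Handlebodies spanned by a Family of Manifolds}\label{top}

We first fix some conventions. Corners are rounded without mention. On $\R^{2N}$ and on $D^{2N}$ we use the radial Liouville form $\lst$. Let a $2N$-manifold with a non-degenerate $2$-form be given. An embedding into $\R^{2N}$ is called \emph{almost symplectic} if the pullback of $d\lst$ is homotopic to the given form. This property is preserved by products and by scaling.

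\begin{prop}\label{fam}
Let $d\geq3$, and put $r=1$ if $d$ is odd and $r=2$ if $d$ is even. There are a closed connected orientable $d$-manifold $P_d$ and a Liouville form $\lambda_d$ on $L_d:=P_d\x D^r$ such that $L_d\x D^2$ admits an almost symplectic embedding.
\end{prop}

The proof is given at the end of this section. We set $\sP=\{P_3,P_4,\ldots\}$.

\begin{dfn}\label{handle}
A \emph{$\sP$-handle} is a product
\[
\cH=L_d\x D^{2l}\x[-1,1]_p\x[-1,1]_q,\qquad l\geq1,
\]
with the $1$-form $\lambda_\cH=\lambda_d+\lst+2p\,dq+q\,dp$. Its \emph{attaching region} is $A=\{q=\pm1\}$.
\end{dfn}

\begin{dfn}\label{body}
A $2n$-dimensional cobordism $W$ with a non-degenerate $2$-form $\eta$ is a \emph{$\sP$-handlebody} if it arises from $\partial_-W\x[0,1]$ by attaching, in any order,
\begin{itemize}
\item ordinary handles of index at most $n$,
\item $\sP$-handles on which $\eta$ is homotopic to $d\lambda_\cH$.
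\end{itemize}
\end{dfn}

\begin{prop}\label{trade}
Every $2n$-dimensional cobordism of index at most $2n-4$ with a non-degenerate $2$-form is a $\sP$-handlebody.
\end{prop}

We shall use the following theorem of Wall \cite[Thm.~3]{wall}. If $N$ is a connected cobordism and $(N,\partial_+N)$ is $c$-connected, where $c\leq\dim N-4$, then $N$ has index at most $\dim N-c-1$.

\begin{proof}
Let $E$ be a connected cobordism which consists of a collar on $M=\partial_-E$ and a single handle of index $k$, where $n<k\leq2n-4$. By induction on the index it suffices to decompose $E$ as
\[
E=E_-\cup\cH\cup E_+,
\]
where $E_\pm$ are cobordisms of index at most $k-1$ and $\cH$ is a $\sP$-handle as in Def.~\ref{body}.

Put $c=2n-k\geq4$, $d=k-1$ and $P=P_d$, and note that $k\geq6$. Since $c\equiv k \bmod 2$, we have $c=r+2l+1$ for some $l\geq1$. Thus the $\sP$-handle formed with $d$ and $l$ has dimension $2n$, and
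\[
\cH=F\x[-1,1]_q,\qquad F=L_d\x D^{2l}\x[-1,1]_p\cong P\x D^c.
\]
By Prop.~\ref{fam} there is an embedding $F\subset\operatorname{int}D^{2n-1}$ whose product with $[-1,1]_q$ is almost symplectic. We regard $P=P\x\{0\}$ as a submanifold of $D^{2n-1}$. A thin collar of $M$ will belong to $E_-$, and we suppress it from the notation.

\textbf{The $\sP$-handle.} Extend the core of the $k$-handle down to $M$. Choose an embedding of $D^{2n-1}\x[-1,3]$ into $E$ which meets $\partial E$ precisely in $D^{2n-1}\x\{-1\}\subset M$ and misses the core and the cocore. This set is contractible. If the embedding is suitably oriented, $\eta$ is therefore homotopic to the standard form on it. Let $\cB$ be the ball $D^{2n-1}\x[1,3]$.

The cylinder $P\x[-1,1]$ joins $M$ to $\partial\cB$. Form its boundary connected sum with the core, along an arc in $M$. The result $Z$ is again diffeomorphic to $P\x[-1,1]$, and it meets the cocore transversally in one point. Near its upper end $Z$ has the normal framing given by $F$. This framing extends over $Z$, and so a tubular neighborhood of $Z$ becomes a copy of $\cH$. The form $\eta$ is homotopic to $d\lambda_\cH$ near the upper end, and hence on all of $\cH$.

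\textbf{The cobordism $E_-$.} Identify $P$ with the upper end of $Z$ in the sphere $\partial\cB$. Choose disjoint circles $\gamma_a\subset P$ which generate $H_1(P)$. We claim that there are disjoint discs $\Delta_a\subset\partial\cB$ of dimension $c+1$ which meet $P$ transversally, and precisely in $\gamma_a\subset\operatorname{int}\Delta_a$.

Indeed, $P$ has codimension $c\geq4$. By general position the $\gamma_a$ bound disjoint embedded $2$-discs $\delta_a$, which leave $P$ in the direction of the first normal vector and do not meet it again. Along $\gamma_a$, the other $c-1$ normal vectors of $P$ form a partial normal frame of $\delta_a$. It extends over $\delta_a$, because the Stiefel manifold of $(c-1)$-frames in $\R^{2n-3}$ is $(k-3)$-connected. Enlarge $\delta_a$ slightly and thicken it in the directions of this frame to obtain $\Delta_a$.

Push the interiors of the $\Delta_a$ into $\cB$ and remove thin open neighborhoods of the resulting discs. What remains is a manifold $\cB'$ which consists of a ball with one trivially attached $(k-2)$-handle for each $a$. The cocore of that handle is the region between $\Delta_a$ and its pushed copy. The class in $H^{k-2}(\cB')$ dual to this cocore restricts on $P$ to the Poincar\'e dual of $\pm\gamma_a$. Therefore
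\begin{equation}\label{onto}
H^{k-2}(\cB')\to H^{k-2}(P)\quad\text{is surjective.}
\end{equation}
We take $\cH$ so thin that its upper end lies in $\partial\cB'$. Let $E_-$ be the disjoint union of $\cB'$ and the collar of $M$. It has index at most $k-2$. Put $E_0=E_-\cup\cH$, and let $E_+$ be the closure of $E-E_0$.

\textbf{The index of $E_+$.} The manifold $E_0$ is a regular neighborhood of the union of $M$ and a complex of codimension $c\geq 4$. Moreover, $E$ arises from $\partial_+E$ by attaching a $c$-handle. Hence $\partial_+E$ and $E_+$ are connected, and the inclusions $\partial_+E\subset E_+\subset E$ are isomorphisms on $\pi_1$. Let $\Lambda=\Z[\pi_1E]$. Duality and excision give
\begin{equation}\label{dual}
H_j(E_+,\partial_+E;\Lambda)\cong H^{2n-j}(E,E_0;\Lambda).
\end{equation}
The space $E_0$ is homotopy equivalent to $M\cup Z\cup\cB'$, and $\cB'$ is a wedge of $(k-2)$-spheres up to homotopy. In particular it is simply connected, and excision gives
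\[
H^*(E_0,M;\Lambda)\cong H^*(\cB',P)\otimes\Lambda.
\]
This group vanishes in degrees above $k$. In degree $k$ it is $H^{k-1}(P)\otimes\Lambda\cong\Lambda$, and in degree $k-1$ it vanishes by \eqref{onto}. The group $H^*(E,M;\Lambda)$ is a copy of $\Lambda$ in degree $k$, generated by the class dual to the cocore. Since $Z$ meets the cocore once, the map $H^k(E,M;\Lambda)\to H^k(E_0,M;\Lambda)$ is an isomorphism.

The exact sequence of the triple now shows that $H^i(E,E_0;\Lambda)=0$ for all $i\geq k$. By \eqref{dual} and the Hurewicz theorem, $(E_+,\partial_+E)$ is $c$-connected. As $c\leq2n-4$, Wall's theorem shows that $E_+$ has index at most $k-1$.
\end{proof}

It remains to construct the family $\sP$. We recall the solvmanifolds of \cite{mnw}. Let $m\geq1$ and let $K$ be a totally real number field of degree $m+1$. Write $a_0,\ldots,a_m$ for the real conjugates of $a\in K$. They embed the ring of integers $\cO$ as a lattice in $\R^{m+1}$. Let $U$ be a subgroup of finite index in the group of totally positive units. Then $u_0\cdots u_m=1$ for $u\in U$, and by Dirichlet's theorem $u\mapsto(u_1,\ldots,u_m)$ embeds $U$ as a lattice in $\R_{>0}^m$.

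On $\R^{m+1}\x\R^m_{>0}$ we use coordinates $x_0,\ldots,x_m,y_1,\ldots,y_m$, and we put $y_0=(y_1\cdots y_m)^{-1}$. The group $\cO\rtimes U$ acts by $x_i\mapsto u_ix_i+a_i$ and $y_i\mapsto u_iy_i$. The quotient $Y$ is a closed manifold of dimension $2m+1$. It is the flat bundle over the torus $B=\R_{>0}^m/U$ whose fibre is the torus $T=\R^{m+1}/\cO$ with its linear $U$-action. Passing to a finite covering of $B$ amounts to shrinking $U$.

We frame $Y$ by the invariant vector fields $y_i\partial_{x_i}$ for $0\leq i\leq m$ and $y_i\partial_{y_i}$ for $1\leq i\leq m$. They induce translation invariant framings on $B$ and on each fibre. On $Y\x[-1,1]_s$ consider
\begin{equation}\label{form}
\lambda=s\,\frac{dx_0}{y_0}+\sum_{i=1}^m\frac{dx_i}{y_i},\qquad
d\lambda=\Bigl(ds+s\sum_{i=1}^m\frac{dy_i}{y_i}\Bigr)\wedge\frac{dx_0}{y_0}+\sum_{i=1}^m\frac{dx_i\wedge dy_i}{y_i^2}.
\end{equation}
The form $d\lambda$ is symplectic, and its Liouville field is $(m+1)s\,\partial_s-\sum_{i=1}^m y_i\partial_{y_i}$. So $\lambda$ is a Liouville form. Along $s=0$ the form $d\lambda$ has constant coefficients with respect to our framing together with $\partial_s$.

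We shall embed $Y$ in codimension three once $U$ is small enough. For torus bundles over the circle, related results were proved by explicit isotopies in \cite{dlwy}. Our argument is homotopy theoretic and rests on a simple observation.

\begin{lem}\label{sec}
Let $\mathcal E\to B$ be a fibration, $\mathcal F$ its fibre over the base point and $e\in\mathcal F$. Assume that the path component of $e$ has a finite orbit under $\pi_1B$ and that $\pi_s(\mathcal F,e)$ is finite for $1\leq s\leq m$. Then the pullback of $\mathcal E$ to some finite covering of $B$ has a section through $e$.
\end{lem}

\begin{proof}
After passing to a covering and to a component of $\mathcal E$ we may assume that $\mathcal F$ is connected. Then $\pi_1\mathcal E$ is an extension of $\Z^m$ by a finite group. It splits over a subgroup of finite index, so that over a further covering there is a section on the $2$-skeleton. The remaining obstructions lie in the groups $H^{s+1}(B;\pi_s\mathcal F)$ with $2\leq s<m$. Each of them dies on a finite covering: first make the finite coefficient system trivial, and then pull back along the multiplication of the torus by the order of $\pi_s\mathcal F$. We remove them one after another.
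\end{proof}

The identity of a closed stably framed $d$-manifold $N$ defines a class $[N]$ in the framed bordism group $\pi_d^s(N_+)$. It is represented by the Pontryagin-Thom collapse.

\begin{lem}\label{desus}
For a suitable $U$, the class $[Y]$ is the stabilization of a map $S^{2m+3}\to\Sigma^2Y_+$.
\end{lem}

\begin{proof}
Consider the pointed $U$-space $X=\Sigma^2T_+$ and the flat bundle over $B$ with fibre $\Omega^{m+3}X$. Let $G\subset\pi_{m+3}(X)$ consist of those classes which extend to a section of this bundle over some finite covering of $B$. Clearly $G$ is a subgroup.

\textbf{Step 1.} \emph{If $ax\in G$ for an integer $a\geq1$, then $x\in G$. In particular, $G$ contains all elements of finite order.}

The homotopy groups of $X$ are finitely generated. Hence the homotopy fibres of the $a$-th power map of $\Omega^{m+3}X$ have finitely many components and finite homotopy groups. Take a section extending $ax$, and consider the fibration of its lifts, up to homotopy, through the fibrewise power map. The class $x$ gives a point in its fibre over the base point. Now apply Lemma~\ref{sec}.

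\textbf{Step 2.} \emph{The group $G$ contains the top cell.}

Choose a basis of $\cO$, so that $T=(S^1)^{m+1}$. For $I\subset\{0,\ldots,m\}$ let $pr_I\colon T_+\to S^{|I|}$ be the projection to the smash product of the factors in $I$. The suspension of $\sum_I\Sigma\, pr_I$ is a homology isomorphism of simply connected spaces, and so a homotopy equivalence
\[
\Phi\colon X\to\bigvee_IS^{|I|+2}.
\]
Let $\iota_I\in\pi_{|I|+2}(X)$ correspond to the inclusions of the summands. We write $\iota\in\pi_{m+3}(X)$ for the top one.

Multiplication by $2$ on $T$ induces an equivariant self-map $\mu$ of $X$. Using the outer suspension coordinate to form sums and multiples, we obtain the equivariant self-map
\[
f=(\mu-1)\circ(\mu-2)\circ\cdots\circ(\mu-2^m).
\]
Under $\Phi$, the map $\mu$ corresponds to the wedge of the maps of degree $2^{|I|}$. Since $\Phi$ is a suspension, it respects sums. Hence $f$ corresponds to the wedge of maps of degree zero on the lower spheres and of degree
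\[
a=\prod_{w=0}^m(2^{m+1}-2^w)
\]
on the top sphere. In particular $f_*\iota=a\iota$.

The mapping telescope $X_\infty$ of $f$ is thus a $U$-space of the homotopy type of the localized sphere $S^{m+3}[\frac1a]$. The group $U$ acts trivially on $\pi_{m+3}(X_\infty)$, because it preserves the orientation of $T$. By Serre's theorem the groups $\pi_{m+3+s}(X_\infty)$ are finite for $1\leq s\leq m$. By Lemma~\ref{sec}, the image of $\iota$ extends over a finite covering to a section of the bundle with fibre $\Omega^{m+3}X_\infty$. By compactness this section lies in a finite part of the telescope, which retracts equivariantly to $X$. So $f^N_*\iota=a^N\iota$ lies in $G$ for some $N$. Step~1 gives $\iota\in G$.

\textbf{Step 3.} \emph{The class $[T]\in\pi^s_{m+1}(T_+)$ is the stabilization of an element of $G$.}

The class $(pr_I)_*[T]$ is represented by a torus of dimension $m+1-|I|$ with a translation invariant framing. For the top summand it is $\pm1$. Otherwise it is the $(m+1-|I|)$-th power of the stable Hopf class, hence the stabilization of the composite of Hopf maps $h_I\colon S^{m+3}\to S^{|I|+2}$. Each $h_I$ has finite order, since $\pi_{m+3}(S^{m+2})=\Z/2$. So $[T]$ is the stabilization of
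\[
\pm\iota+\sum_{|I|\leq m}\iota_I\circ h_I,
\]
and this element lies in $G$ by Steps~1 and~2.

\textbf{Step 4.} After shrinking $U$, we extend this element to a section $\sigma$ of the bundle with fibre $\Omega^{m+3}X$. Its stabilization is a section of the bundle with fibre
\[
\mathcal Q=\operatorname{colim}_N\Omega^{m+1+N}\Sigma^NT_+.
\]
The fibrewise Pontryagin-Thom collapse of $Y\to B$ is a second section $\tau$. The two are homotopic over the base point, and $\pi_s\mathcal Q=\pi^s_{m+1+s}(T_+)$ is finite for all $s\geq1$. Apply Lemma~\ref{sec} to the fibration of paths between them. After shrinking $U$ once more, $\sigma$ is stably homotopic to $\tau$.

The section $\sigma$ induces a map $B_+\wedge S^{m+3}\to\Sigma^2Y_+$. By Freudenthal's theorem, $[B]$ is represented by a map $S^{2m+3}\to B_+\wedge S^{m+3}$. The collapse of $Y$ is the collapse of $B$ followed by the fibrewise collapse. So the composite of these two maps represents $[Y]$.
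\end{proof}

The next lemma is an instance of Browder's embedding method \cite{bemb}. We include the proof, since $Y$ is not simply connected and we have to keep track of the framing.

\begin{lem}\label{brow}
Let $N$ be a closed connected stably framed manifold of odd dimension $d\geq3$. Assume that $[N]$ is the stabilization of a map $\sigma\colon S^{d+2}\to\Sigma^2N_+$. Then $N\x D^3$ embeds into $\R^{d+3}$ in such a way that the standard framing induces the given stable framing.
\end{lem}

\begin{proof}
Let $C=\Sigma^2N_+\cup_\sigma e^{d+3}$. This complex is simply connected. Since $\sigma$ has degree one, we have $H_{d+2}(C)=H_{d+3}(C)=0$. Consider the map
\[
\kappa\colon N\x S^2\to(N\x S^2)/(N\x\{\infty\})=\Sigma^2N_+\subset C,
\]
and turn it into an inclusion by means of its mapping cylinder. The space $(N\x D^3)/(N\x\{\infty\})$ is contractible. Hence $S=(N\x D^3)\cup_\kappa C$ is homotopy equivalent to $S^{d+3}$, and its fundamental class restricts to that of $(N\x D^3,N\x S^2)$. By the five lemma, $(C,N\x S^2)$ satisfies Poincar\'e duality with integer coefficients.

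Frame $N\x S^2$ as the boundary of $N\x D^3$. The framed bordism class of $\kappa$ has a component in $\pi^s_{d+2}$, which is zero. Its reduced component is the image of the stabilization of $\sigma$, which is zero in $C$. So there is a compact framed manifold $R$ with $\partial R=N\x S^2$ and an extension $g\colon R\to C$ of $\kappa$. This is a normal map of degree one which is the identity on the boundary.

Write $d+3=2j\geq6$. By surgery below the middle dimension we make $g$ $j$-connected. The closed framed manifold $S'=(N\x D^3)\cup R$ is simply connected. The induced map $S'\to S$ has the same homology kernel as $g$. Thus $S'$ is $(j-1)$-connected, and the quadratic form on the kernel of $g$ is the one on $H_j(S')$ defined by the framing. Replace $R$ by its connected sum with $S'$, taken with the opposite orientation and mapped to a point. Then the signature, resp.\ the Arf invariant, of the kernel vanishes. By the fundamental theorem of simply connected surgery \cite[II.1.2]{bsurg}, further framed surgeries in the interior turn $g$ into a homotopy equivalence.

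Now $(N\x D^3)\cup R$ is a framed homotopy sphere. Remove an open ball from $R$. By the $h$-cobordism theorem what remains is a disc. It contains $N\x D^3$, and its framing is standard up to homotopy and orientation.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{fam}]
For $d=2m+1$ choose $U$ as in Lemma~\ref{desus}. Put $P_d=Y$, and let $\lambda_d$ be the form \eqref{form}. Lemma~\ref{brow} gives an embedding of $L_d\x D^2\cong Y\x D^3$ into $\R^{d+3}$. We have two framings on $L_d\x D^2$: the Euclidean one, and the framing of $Y$ together with the coordinate vector fields. They are stably homotopic. They are even homotopic, because $\dim Y\leq(d+3)-2$. In the second framing the symplectic form has constant coefficients along $Y\x\{0\}$. It is therefore homotopic to a constant form on $\R^{d+3}$. After composing with a reflection, if necessary, the embedding is almost symplectic.

For even $d$ put $P_d=P_{d-1}\x S^1$. Let $L_d$ be the product of $L_{d-1}$ and the annulus $S^1\x[-1,1]$ with its standard Liouville form. The annulus embeds symplectically into $\R^2$, and we take the product of the embeddings.
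\end{proof}

\section{Liouville Structures}\label{geo}

We come to the geometric half of the argument. It does not use the embeddings of Prop.~\ref{fam}, but only the Liouville forms $\lambda_d$.

\begin{thm}\label{real}
A formal Liouville cobordism of dimension $2n\geq6$ which is a $\sP$-handlebody is realizable.
\end{thm}

Together with Prop.~\ref{trade} this proves Thm.~\ref{main}. Cor.~\ref{cor} follows, since the manifolds listed there have index at most $2n-4$.\bigskip

We recall the $h$-principle that we need. Let $(V,\zeta)$ and $(M,\xi)$ be cooriented contact manifolds. A \emph{formal contact embedding} consists of an embedding $f\colon V\to M$ and a homotopy $F_s\colon TV\to TM$ of fibrewise injective bundle maps over $f$ such that
\begin{itemize}
\item $F_0=df$,
\item $F_1^{-1}(\xi)=\zeta$, and $F_1$ preserves the coorientations and the conformal symplectic structures.
\end{itemize}
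It is \emph{genuine} if $F_s=df$ for all $s$.

\begin{thm}[Gromov {\cite[3.4.3]{gr}}, see {\cite[Sec.~12.3]{emi}}]\label{grom}
Let $V$ be an open manifold with $\dim V\leq\dim M-2$. Near any compact subset of $V$, every formal contact embedding into $M$ is homotopic, through formal contact embeddings, to a genuine one.
\end{thm}

There is no such statement in codimension zero in general. The attaching region $A$ of a $\sP$-handle is an exception, because it can be shrunk into a neighborhood of a submanifold of positive codimension. The form $\lambda_\cH$ restricts on $A$ to the contact form
\[
\alpha_A=\lambda_d+\lst\pm dp.
\]

\begin{lem}\label{emb}
Let $\dim M=\dim A$. Every formal contact embedding $A\to M$ is homotopic to a genuine one.
\end{lem}

\begin{proof}
Write $A=A_0\x D^{2l}$ with $A_0=L_d\x[-1,1]_p\x\{\pm1\}$. Then $A_0=A_0\x\{0\}$ is a compact contact submanifold of codimension $2l\geq2$. Enlarge it slightly to an open manifold and apply Thm.~\ref{grom}. We obtain a homotopy of formal contact embeddings of $A_0$ which ends with a genuine one.

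By the isotopy extension theorem and homotopy lifting, this homotopy extends to a homotopy of formal contact embeddings of $A$. At its end, $F_s$ agrees with $df$ on $TA_0$. On the normal bundle of $A_0$, the family $F_s$ deforms the framing given by $df$ into a conformally symplectic framing. We apply the neighborhood theorem for contact submanifolds \cite[Thm.~2.5.15]{gebook} with the latter framing. It gives a genuine contact embedding $e$ of $A_0\x D^{2l}(\epsilon)$ for some $\epsilon>0$. By the uniqueness of tubular neighborhoods, $e$ is homotopic to the restriction of the given formal embedding.

Let $X_d$ and $X_{\mathrm{st}}$ be the Liouville fields of $\lambda_d$ and $\lst$. The flow $\psi_t$ of
\[
-(X_d+X_{\mathrm{st}}+p\,\partial_p)
\]
maps $A$ into itself for $t\geq0$, and $\psi_t^*\alpha_A=e^{-t}\alpha_A$. For large $t$ we have $\psi_t(A)\subset A_0\x D^{2l}(\epsilon)$. Then $e\circ\psi_t$ is the required embedding.
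\end{proof}

The gluing in the next lemma is Avdek's Liouville connect sum \cite{av}, which generalizes Weinstein's $1$-handle \cite{we}.

\begin{lem}\label{glue}
Let $\lambda$ be a Liouville form on a cobordism $W'$, and let $e\colon A\to\partial_+W'$ be a genuine contact embedding of codimension zero. After enlarging $W'$ by a collar, $\lambda$ extends to a Liouville form on $W'\cup_e\cH$ which is a constant multiple of $\lambda_\cH$ on the handle.
\end{lem}

\begin{proof}
We have $e^*\lambda=g\,\alpha_A$ for a positive function $g$. Choose a constant $C>\max g$. Extend $\log(C/g)\circ e^{-1}$ to a positive function on $\partial_+W'$, and add to $W'$ the part of the symplectization below its graph. Then $e^*\lambda=C\alpha_A$ on the new boundary.

The Liouville field of $C\lambda_\cH$ is
\[
X_d+X_{\mathrm{st}}+2p\,\partial_p-q\,\partial_q.
\]
It points into $\cH$ along $A$ and out of $\cH$ along all other faces. Near a transverse hypersurface, a Liouville form is determined by its restriction and its flow. So if we use the two Liouville flows as collar coordinates, $\lambda$ and $C\lambda_\cH$ fit together to a smooth form. Every face of the positive boundary of the union is positively transverse to the Liouville field. This persists when the corners are rounded.
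\end{proof}

\begin{proof}[Proof of Thm.~\ref{real}]
We argue by induction over the handles. Assume that a Liouville form $\lambda$ has been constructed on the union $W'$ of the collar and the first few handles. By extending the homotopy over $W$, we may also assume that $\eta=d\lambda$ near $W'$. This does not affect the condition on the remaining $\sP$-handles in Def.~\ref{body}. If the next handle is an ordinary one, we apply Thm.~\ref{elia}.

Let the next handle be a $\sP$-handle $\cH$, attached by $f\colon A\to\partial_+W'$. On $\cH$ the form $\eta$ is homotopic to $d\lambda_\cH$. After a homotopy relative to $W'$ we may therefore assume that $\eta=d\lambda_\cH$ on $\cH$ outside a collar $A\x[0,1]$ of the attaching region. Up to a contractible choice, a non-degenerate $2$-form along a cooriented hypersurface is the same as an almost contact structure on it. Hence $\eta$ on this collar is a homotopy of almost contact structures on $A$. It leads from the pullback under $f$ of the contact structure of $\partial_+W'$ to $\ker\alpha_A$. Lifting it to a path of automorphisms of $TA$ turns $f$ into a formal contact embedding $(f,F_s)$.

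Conversely, any formal contact embedding $(f,F_s)$ determines in this way a non-degenerate $2$-form on $W'\cup_f\cH$. A homotopy of formal contact embeddings gives a family of such manifolds and forms. So it changes the result only by a diffeomorphism and a homotopy, both fixed near $\partial_-W$. By Lemma~\ref{emb} we may thus assume that $(f,F_s)$ is genuine. In that case the form which it determines is homotopic to the symplectic form of Lemma~\ref{glue}. This completes the induction step.
\end{proof}

\begin{rem}
The bound $2n-4$ comes from the condition $l\geq1$ in Def.~\ref{handle}, which Lemma~\ref{emb} needs in order to apply Thm.~\ref{grom}. A $\sP$-handle with $l=0$ would have index $2n-3$ or $2n-2$ in the sense of Prop.~\ref{trade}. To attach it, one would have to embed $L_d$ as a Liouville hypersurface in a prescribed isotopy class. We do not know whether this is always possible.
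\end{rem}

\end{document}
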